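# Friedman's theorem for arbitrary degree sequences, via the Bethe–Hessian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in the configuration model with any degree sequence of minimum degree at least $\delta$, all nontrivial eigenvalues of the simple random walk have modulus at most $2\sqrt{\delta-1}/\delta+o(1)$ with high probability. The bound is attained when a positive fraction of the half-edges lie at vertices of degree $\delta$. This determines a limit left open by Dogon and Maor. We also show that a random graph with any bounded degree sequence is almost Ramanujan with respect to its own universal cover. Both results come from counting the negative eigenvalues of the Bethe–Hessian, as Stephan and Zhu did for community detection. We need the count at parameters inside the non-backtracking bulk, and we obtain it from an entropy inequality.

## 1. Introduction

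Let $\mathbf d=(d_v)_{v\in V}$ be positive integers with even sum $N$. Put $n=|V|$, and let $m_d$ be the number of vertices of degree $d$. The *configuration model* $G$ is given by a uniform perfect matching $h\mapsto\bar h$ of the half-edges
$$\Omega=\{(v,i):v\in V,\ 1\le i\le d_v\}.$$
Let $A$ be its adjacency matrix, where a loop counts twice. Put
$$D=\operatorname{diag}(d_v),\qquad A_0=A-\mathbf d\mathbf d^{\top}/N .$$
Let $1=\omega_1\ge\dots\ge\omega_n$ be the eigenvalues of the random walk $D^{-1}A$. Then
$$\lambda(G):=\max_{i\ge2}|\omega_i|=\|D^{-1/2}A_0D^{-1/2}\|.$$
Write $\rho_\delta=2\sqrt{\delta-1}/\delta$. Throughout, "whp" means with probability tending to $1$ as $N\to\infty$, uniformly over the degree sequences allowed in the statement.

### Previous results

For $d$-regular graphs, Friedman [F] proved Alon's conjecture that $\lambda(G)\le\rho_d+o(1)$ whp. Other proofs and much finer estimates are in [Bo, CGTV, HMY]. Analogues are known for random lifts [BCo], bipartite biregular graphs [BDH] and regular block models [Bw2]. In all these models the universal cover is a fixed tree. For a general degree sequence it is random.

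For general degree sequences, the upper bounds we know of are not sharp. Conductance estimates give $\omega_2\le1-c$ when the minimum degree is at least $3$ [GMS]. The Kahn–Szemerédi method gives $\lambda(G)=O(\delta^{-1/2})$ when all degrees are comparable to $\delta$ [BFSU].

Dogon and Maor [DM, Theorem 1.4] consider bounded degree sequences whose limiting degree law has minimum $\delta$. They show that the limiting spectral measure has edge $\rho_\delta$, so that $\omega_2\ge\rho_\delta-o(1)$. They point out that for $\delta\ge3$ this does not establish $\omega_2\to\rho_\delta$. Their simulations do not decide the question either: with degrees $3$ and $12$ they find $\omega_2\approx0.81$ at $n=50{,}000$, while $\rho_3\approx0.94$.

### New results

**Theorem 1.** Fix $\delta\ge2$ and $\varepsilon,\sigma>0$. Suppose all degrees are at least $\delta$. No upper bound on the degrees is assumed.

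(a) Whp, $\lambda(G)\le\rho_\delta+\varepsilon$.

(b) If also $m_\delta\ge\sigma N$, then $\omega_2\to\rho_\delta$ and $\omega_n\to-\rho_\delta$ in probability.

A vanishing fraction of exceptional vertices can change the answer. For example, $N^{2/3}$ vertices of degree one create isolated edges. The next theorem covers every bounded degree sequence, including such cases. Define
$$\varphi_t(d)=t+\frac{d-1}{t}\qquad(t\ge1).$$
Given weights $w:\{1,\dots,\Delta\}\to(0,\infty)$, let $W=\operatorname{diag}(w(d_v))$. Let $\rho_w(G)$ be the norm of the lift of $W^{-1/2}AW^{-1/2}$ to $\ell^2$ of the universal cover of $G$. If $G$ is disconnected, the cover has one tree for each component.

**Theorem 2.** Fix $\Delta$ and $w$. Uniformly over degree sequences bounded by $\Delta$,
$$\|W^{-1/2}A_0W^{-1/2}\|-\rho_w(G)\to0\quad\text{in probability}.$$
If the set of degrees is a fixed set $\mathcal S$, and each occurs with frequency bounded away from zero, then both terms converge to
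$$\rho_w(\mathcal S):=\min_{t\ge1}\ \max_{d\in\mathcal S}\ \frac{\varphi_t(d)}{w(d)}.$$

For $w(d)=d$, this says that $\lambda(G)$ equals the spectral radius of the walk on the universal cover, up to $o(1)$. For $w\equiv1$, interlacing shows that all eigenvalues of $A$ except the largest are bounded in modulus by the spectral radius of the universal cover plus $o(1)$. So $G$ is almost Ramanujan in Greenberg's sense [Gr].

Both theorems rest on a statement about the Bethe–Hessian [SKZ],
$$H(t)=(t^2-1)I-tA+D.$$
Put $\Lambda_t=\operatorname{diag}(\varphi_t(d_v))=(t-t^{-1})I+t^{-1}D$, so that $H(\pm t)=t(\Lambda_t\mp A)$.

**Theorem 3.** Fix $\varepsilon>0$. For arbitrary degree sequences, whp,
$$|\langle f,A_0f\rangle|\le\langle f,(\Lambda_t+\varepsilon D)f\rangle\qquad\text{for all }f\in\mathbb R^V\text{ and all }t\ge1 .$$
In particular, $H(t)+\varepsilon|t|D$ has at most one negative eigenvalue for every $t\ge1$, and none for every $t\le-1$.

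If $\sum_v d_v^2=O(N)$, then the probability that $G$ is simple stays bounded away from zero as $N\to\infty$ [J]. Under this condition all three theorems therefore hold for the uniform simple graph with the given degrees.

**Corollary 4.** Let $G$ be the Erdős–Rényi graph $G(n,c/n)$, with $c>0$ fixed.

(a) For every $\tau>0$, the second largest eigenvalue of $(D+\tau I)^{-1/2}A(D+\tau I)^{-1/2}$ converges in probability to $(1+\tau)^{-1/2}$.

(b) If $c\ge2$, then whp $\max\{-\operatorname{tr}(AX):X\succeq0,\ X_{vv}=1\}\le(2\sqrt{c-1}+o(1))n$.

The link between the matrix in (a) and $H(\sqrt{1+\tau})$ is due to [DCT]. The non-backtracking estimates of [BLM] reach only the range $\tau\ge c-1$. In (b), the Bethe–Hessian certificate at $t=\sqrt c$, used by Fan and Montanari [FM], gives the larger constant $2\sqrt c-1/\sqrt c$.

### Method

Stephan and Zhu [SZ] showed that in the sparse block model of mean degree $c\ge2$, the negative outliers of $H(\pm\sqrt c)$ count exactly the informative directions of the mean matrix. Degree fluctuations create no others. Dong and McKenzie [DMc] extended this to $c>1$. The negative directions in [SZ] come from local martingales on the limiting tree, on which the quadratic form of $H(t)$ can be computed.

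We apply this principle to the configuration model, whose mean matrix is essentially of rank one. Theorem 1 needs the count at $t=\sqrt{\delta-1}$. The upper bound in [SZ] uses the Ihara–Bass formula, and works only when $t$ lies outside the bulk of the non-backtracking spectrum. Here that would require $t\ge\sqrt\nu$, where $\nu=\sum_v d_v(d_v-1)/N$. In the example of [DM] one has $\nu=8$, and the resulting bound $\varphi_{\sqrt8}(3)/3$ exceeds $1$.

To get inside the bulk, we reverse the test-vector argument.

1. The negative part of $H(t)$ is small in Frobenius norm. Hence any delocalized negative direction is close to a local function of a very sparse labelling of the vertices (Section 5).
2. An entropy inequality shows that the branches of a sparsely labelled random graph are almost conditionally independent (Section 3).
3. A martingale decomposition then shows that the centred Bethe–Hessian is almost nonnegative on all such local functions (Section 4).
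4. Localized vectors are handled by the sparsity of small sets (Section 2).

The proofs of the three theorems are self-contained and do not use Friedman's theorem. They give no useful rate of convergence.

All logarithms are natural. Unmarked norms and inner products are Euclidean. **In Sections 2–5 all degrees are at most a fixed $\Delta$**, so $n\le N\le\Delta n$.

## 2. Small sets

Let $\Omega_v$ be the set of half-edges at $v$. Call a diagonal matrix $\Lambda$ *admissible* for $G$ if there are numbers $g_h>0$ such that, for all $v$ and all $h\in\Omega_v$,
$$g_hg_{\bar h}\le1,\qquad \frac1{g_h}+\sum_{h'\in\Omega_v\setminus\{h\}}g_{\bar h'}\le\Lambda_{vv}.\tag{1}$$
The matrix $\Lambda_t$ is admissible, with $g\equiv1/t$. The next lemma is a weighted form of the orientation bound in [Ha].

**Lemma 5.** Let $\Lambda$ be admissible and $\eta\ge0$. Suppose every subset $U'$ of $U\subset V$ spans at most $(1+\eta)|U'|$ edges. Then $|\langle f,Af\rangle|\le(1+\eta)\langle f,\Lambda f\rangle$ for all $f$ supported on $U$.

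*Proof.* By the fractional form of Hall's theorem, each edge inside $U$ can split one unit of mass between its ends so that each vertex receives at most $1+\eta$. That is, there are $q_h\ge0$ with $q_h+q_{\bar h}=1$ on these edges and $\sum_{h\in\Omega_v}q_h\le1+\eta$. We set $q_h=0$ on all other edges.

For an edge inside $U$ with $h\in\Omega_u$ and $\bar h\in\Omega_v$,
$$2|f_uf_v|\le q_h\Big(\frac{f_u^2}{g_h}+g_hf_v^2\Big)+q_{\bar h}\Big(\frac{f_v^2}{g_{\bar h}}+g_{\bar h}f_u^2\Big).$$
Sum over these edges. Put $s_u=\sum_{h\in\Omega_u}g_{\bar h}$. By (1), $0\le 1/g_h-g_{\bar h}\le\Lambda_{uu}-s_u$ for $h\in\Omega_u$. So the total coefficient of $f_u^2$ is at most
$$s_u+\sum_{h\in\Omega_u}q_h\Big(\frac1{g_h}-g_{\bar h}\Big)\le s_u+(1+\eta)(\Lambda_{uu}-s_u)\le(1+\eta)\Lambda_{uu}.\qquad\square$$

**Lemma 6.** For all $C,\varepsilon>0$ there is $\gamma>0$ such that whp the following holds. For every admissible $\Lambda$ with entries at most $C$, and every $f$ supported on at most $\gamma n$ vertices,
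$$|\langle f,A_0f\rangle|\le\langle f,\Lambda f\rangle+\varepsilon\|f\|^2 .$$

*Proof.* Let $\eta=\varepsilon/(2C)$. Fix a set of $s\le n/(4\Delta)$ vertices and reveal the partners of its half-edges one at a time. There are at most $\Delta s$ steps. Each produces an internal edge with conditional probability at most $2\Delta s/n$. So the set spans more than $(1+\eta)s$ edges with probability at most $2^{\Delta s}(2\Delta s/n)^{(1+\eta)s}$.

The probability that this happens for some set of size at most $\gamma n$ is therefore at most
$$\sum_{1\le s\le\gamma n}\big(C'(s/n)^\eta\big)^s,\qquad C'=e\,2^\Delta(2\Delta)^{1+\eta}.$$
Choose $\gamma\le1/(4\Delta)$ with $C'\gamma^\eta\le1/2$ and $\Delta^2\gamma\le\varepsilon/2$. The sum tends to zero by dominated convergence. Now apply Lemma 5, together with $\langle\mathbf d,f\rangle^2/N\le\Delta^2\gamma\|f\|^2$. $\square$

## 3. Entropy and colour refinement

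The functional below is a finite version of Bowen's $f$-invariant [Bw1]. Its first-moment meaning and its monotonicity are known in closely related settings [Bw1, BCa, BS]. We prove the forms we need.

Write $\operatorname{Ent}$ for Shannon entropy, $\mathcal I$ for mutual information and $\operatorname{KL}$ for relative entropy. Give $\Omega$ the uniform measure, so that functions on $\Omega$ are random variables. For such a function $Z$, put $\bar Z(h)=Z(\bar h)$. These random variables are defined for a fixed graph.

A *colouring* is a map $c$ on $V$ such that vertices of the same colour have the same degree. For a colour $\chi$, let $n_\chi$ be the size of its class and $d(\chi)$ its degree. Put $X(v,i)=(c(v),i)$, and define
$$s(c)=\frac1N\sum_\chi n_\chi\log\frac{m_{d(\chi)}}{n_\chi},\qquad \Phi(c)=s(c)-\tfrac12\,\mathcal I(X;\bar X).$$

**Lemma 7.** Fix $K$ and $\theta>0$. Whp, every colouring with at most $K$ colours satisfies $\Phi(c)\ge-\theta$.

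*Proof.* Take the colours from $\{1,\dots,K\}$. The *profile* of a colouring and a matching consists of the numbers $d(\chi)$, $n_\chi$ and $N_{xy}=|\{h:X(h)=x,\ \bar X(h)=y\}|$. It determines $s(c)$ and $\Phi(c)$. There are $N^{O(1)}$ profiles.

Fix a profile and put $N_x=\sum_yN_{xy}$. The number of colourings compatible with it is a product of multinomial coefficients, and is at most $e^{Ns(c)}$. For each of them, the number of matchings realizing the profile is
$$\prod_x\frac{N_x!}{\prod_yN_{xy}!}\ \prod_{x<y}N_{xy}!\ \prod_x(N_{xx}-1)!!\ \le\ \frac{\prod_xN_x!}{\prod_{x,y}\sqrt{N_{xy}!}} .$$
There are $(N-1)!!\ge\sqrt{N!/N}$ matchings in all. By Stirling's formula, the ratio is at most
$$N^{O(1)}\exp\Big(-N\operatorname{Ent}(X)+\tfrac N2\operatorname{Ent}(X,\bar X)\Big)=N^{O(1)}e^{-N\mathcal I(X;\bar X)/2}.$$
So the expected number of colourings realizing the profile is at most $N^{O(1)}e^{N\Phi}$. Sum over the profiles with $\Phi<-\theta$. $\square$

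Given a colouring $c_0$, define its *refinements* by
$$c_{k+1}(v)=\big(c_k(v),\bar X_k(v,1),\dots,\bar X_k(v,d_v)\big),\qquad X_k(v,i)=(c_k(v),i).$$
The number of colours of $c_k$ is bounded in terms of $k$, $\Delta$ and the number of colours of $c_0$.

Put $Y_k=(X_k,\bar X_k)$, and let $Y_{-1}$ be constant. In the sequence
$$Y_{-1},\ X_0,\ Y_0,\ X_1,\ Y_1,\ \dots\tag{2}$$
each variable is a function of the next. Also, $Y_k$ is a function of $\bar X_{k+1}$.

For a colour $\chi$ of $c_k$, let $P_\chi$ be the law of $(\bar X_k(v,i))_{i\le d(\chi)}$ when $v$ is uniform in the class of $\chi$. Let $Q_\chi$ be the product of its marginals. Define
$$\alpha_k=\mathcal I(X_k;\bar X_k\mid Y_{k-1}),\qquad \beta_k=\sum_\chi\frac{n_\chi}N\operatorname{KL}(P_\chi\|Q_\chi).$$
These nonnegative numbers measure the dependence across an edge and around a vertex, respectively.

**Lemma 8.** For every $R\ge0$,
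$$s(c_0)-\Phi(c_R)=\frac12\sum_{k=0}^R\alpha_k+\sum_{k=0}^{R-1}\beta_k .$$

*Proof.* For $R=0$ this is the definition of $\Phi$. Since $\operatorname{Ent}(P_\chi)=\operatorname{Ent}(Q_\chi)-\operatorname{KL}(P_\chi\|Q_\chi)$,
$$s(c_{k+1})-s(c_k)=\sum_\chi\frac{n_\chi}N\operatorname{Ent}(P_\chi)=\operatorname{Ent}(\bar X_k\mid X_k)-\beta_k .$$
Since $Y_k$ is a function of each of $X_{k+1}$ and $\bar X_{k+1}$,
$$\mathcal I(X_{k+1};\bar X_{k+1})=\operatorname{Ent}(Y_k)+\alpha_{k+1}=\mathcal I(X_k;\bar X_k)+2\operatorname{Ent}(\bar X_k\mid X_k)+\alpha_{k+1}.$$
Hence $\Phi(c_{k+1})=\Phi(c_k)-\beta_k-\alpha_{k+1}/2$. $\square$

## 4. The Bethe–Hessian on local functions

The next proposition is deterministic. The constant in its error term does not depend on $R$, which is essential in Section 5.

**Proposition 9.** Let $c_0$ be a colouring, $R\ge0$ and $t\ge1$. If $f:V\to[-1,1]$ is a function of $c_R$, then
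$$|\langle f,A_0f\rangle|\le\langle f,\Lambda_tf\rangle+6t\Delta^{3/2}N\sqrt{s(c_0)-\Phi(c_R)} .$$

*Proof.* In this proof $\mathbb E$ is the average over $\Omega$, and $\|u\|_\Omega^2=\mathbb Eu^2$. We regard functions on $V$ as functions on $\Omega$. Put
$$F_k=\mathbb E[f\mid X_k],\qquad F'_k=\mathbb E[f\mid Y_k],\qquad a_k=F_k-F'_{k-1},\qquad b_k=F'_k-F_k .$$
The functions $a_0,b_0,\dots,a_R,b_R$ are the martingale differences of $f$ along (2). They are mutually orthogonal, are bounded by $2$, and sum to $f-\mathbb Ef$. Moreover $b_R=0$, and
$$\sum_k\big(\|a_k\|_\Omega^2+\|b_k\|_\Omega^2\big)\le\mathbb Ef^2=\frac{\langle f,Df\rangle}N\le1.\tag{3}$$

The map $h\mapsto\bar h$ permutes the level sets of $Y_k$, so $u\mapsto\bar u$ commutes with conditioning on $Y_k$. Hence $\bar a_k+\bar b_k$ is orthogonal to $a_l+b_l$ for $l\ne k$, and
$$\frac{\langle f,A_0f\rangle}N=\mathbb E[f\bar f]-(\mathbb Ef)^2=\sum_{k=0}^R\mathbb E\big[(a_k+b_k)(\bar a_k+\bar b_k)\big].\tag{4}$$

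*Step 1: edges.* Let $J$ be a symmetric orthogonal operator on a real inner product space, and let $a\perp b$. Put $\xi=\|a\|^2/t+t\|b\|^2$. Then $2\langle a,Jb\rangle\le\xi$. Applying $\langle u,Ju\rangle\le\|u\|^2$ to $u=a/t+b$ gives
$$t^{-2}\langle a,Ja\rangle+2t^{-1}\langle a,Jb\rangle+\langle b,Jb\rangle\le\xi/t .$$
Adding $1-1/t$ times the first inequality to the second, we get
$$\langle a+b,J(a+b)\rangle\le\xi+(1-t^{-2})\langle a,Ja\rangle .$$
Apply this to each term of (4), with $Ju=\bar u$ and with $Ju=-\bar u$. Using (3),
$$|\langle f,A_0f\rangle|\le\frac{\langle f,Df\rangle}t+\Big(t-\frac1t\Big)N\sum_k\|b_k\|_\Omega^2+N\sum_k|\mathbb E[a_k\bar a_k]| .\tag{5}$$

*Step 2: vertices.* The value $F_k(v,i)$ is the average of $f$ over the $c_k$-class of $v$. So $F_k$ is a function on $V$, namely the orthogonal projection of $f$ in $\mathbb R^V$ onto the functions of $c_k$. The increments $u_k=F_{k+1}-F_k$ therefore satisfy $\sum_{k<R}\sum_vu_k(v)^2\le\|f\|^2$.

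Since $b_k=\mathbb E[u_k\mid Y_k]$,
$$N\|b_k\|_\Omega^2=\sum_vu_k(v)\sum_ib_k(v,i)\le\frac12\sum_vu_k(v)^2+\frac12\sum_v\Big(\sum_ib_k(v,i)\Big)^2 .$$
Put $e_k=N^{-1}\sum_v\sum_{i\ne j}b_k(v,i)b_k(v,j)$. Expanding the last square gives $N\|b_k\|_\Omega^2\le\sum_vu_k(v)^2+Ne_k$. Substituting into (5),
$$|\langle f,A_0f\rangle|\le\langle f,\Lambda_tf\rangle+N\sum_{k\le R}|\mathbb E[a_k\bar a_k]|+tN\sum_{k<R}|e_k| .\tag{6}$$

*Step 3: errors.* For laws $P,Q$ on a finite set and any function $\psi$,
$$|\mathbb E_P\psi-\mathbb E_Q\psi|^2\le2\operatorname{KL}(P\|Q)\,\big(\mathbb E_P\psi^2+\mathbb E_Q\psi^2\big).\tag{7}$$
To see this, write $P-Q=(\sqrt P-\sqrt Q)(\sqrt P+\sqrt Q)$. Then use Cauchy–Schwarz and the standard bound $\sum(\sqrt P-\sqrt Q)^2\le\operatorname{KL}(P\|Q)$.

First let $P$ be the law of $(Y_{k-1},X_k,\bar X_k)$. Let $Q$ keep the laws of $(Y_{k-1},X_k)$ and $(Y_{k-1},\bar X_k)$, but make $X_k$ and $\bar X_k$ conditionally independent given $Y_{k-1}$. Then $\operatorname{KL}(P\|Q)=\alpha_k$.

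Take $\psi=a_k\bar a_k$. Here $a_k$ is a function of $X_k$, $\bar a_k$ is a function of $\bar X_k$, and $\mathbb E[a_k\mid Y_{k-1}]=0$. So $\mathbb E_Q\psi=0$. Also $\psi^2\le4a_k^2$, and $a_k^2$ has the same mean under $P$ and $Q$. By (7),
$$|\mathbb E[a_k\bar a_k]|\le4\sqrt{\alpha_k}\,\|a_k\|_\Omega .$$

Next fix a colour $\chi$ of $c_k$. On its class, $b_k(v,i)$ is for each $i$ a function of $\bar X_k(v,i)$. It has mean zero over the class, because $\mathbb E[b_k\mid X_k]=0$. So $\psi=\sum_{i\ne j}b_k(v,i)b_k(v,j)$ has mean zero under $Q_\chi$.

Moreover $\psi^2\le4\Delta^3\sum_ib_k(v,i)^2$. The sum $\sum_ib_k(v,i)^2$ has the same mean, say $r_\chi$, under $P_\chi$ and $Q_\chi$. By (7),
$$|\mathbb E_{P_\chi}\psi|\le4\Delta^{3/2}\sqrt{r_\chi\operatorname{KL}(P_\chi\|Q_\chi)} .$$
Sum with weights $n_\chi/N$. Since $\sum_\chi n_\chi r_\chi/N=\|b_k\|_\Omega^2$, Cauchy–Schwarz gives
$$|e_k|\le4\Delta^{3/2}\sqrt{\beta_k}\,\|b_k\|_\Omega .$$

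By Cauchy–Schwarz over $k$ and (3), the error terms in (6) total at most
$$4t\Delta^{3/2}N\Big(\sum_{k\le R}\alpha_k+\sum_{k<R}\beta_k\Big)^{1/2}.$$
Lemma 8 and $4\sqrt2<6$ finish the proof. $\square$

## 5. Bounded vectors

**Proposition 10.** Fix $t\ge1$ and $\varepsilon>0$. Whp, every $f\in[-1,1]^V$ satisfies
$$|\langle f,A_0f\rangle|\le\langle f,\Lambda_tf\rangle+\varepsilon n .$$

*Proof.* Fix a sign, and put
$$M=\pm A_0-\Lambda_t,\qquad M'=\pm A-\Lambda_t=-H(\pm t)/t .$$
Both matrices have absolute row sums at most $B=3\Delta+t$. So their norms on $\ell^2$ and on $\ell^\infty$ are at most $B$. Let $M_+$ be the positive part of $M$, obtained by applying $x\mapsto x_+=\max(x,0)$ to its eigenvalues. It suffices to show that whp $\langle f,M_+f\rangle\le\varepsilon n$ for all $f\in[-1,1]^V$.

*Step 1: $\|M_+\|_F^2/n\to0$ in probability.* Let $\kappa>0$. Choose a polynomial $\pi$, of degree $r$ say, within $\kappa$ of $x_+$ on $[-B,B]$.

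Suppose the ball of radius $r$ around $v$ induces a tree $T$. The principal submatrix $M'_T$ is negative semidefinite, by Lemma 5 with $\eta=0$. Also $\pi(M')\mathbf 1_v=\pi(M'_T)\mathbf 1_v$. This vector has norm at most $\kappa$, so $\|M'_+\mathbf 1_v\|\le2\kappa$.

Exploring the ball reveals boundedly many pairs, so it fails to be a tree with probability $O(1/n)$. Thus whp at most $\sqrt n$ vertices fail, and $\|M'_+\|_F^2\le4\kappa^2n+B^2\sqrt n$. Since $M-M'$ has rank one, interlacing gives $\|M_+\|_F^2\le\|M'_+\|_F^2+B^2$. As $\kappa$ is arbitrary, the claim follows.

*Step 2: constants.* Let $C=1+4B(2B+4)$, and fix $\kappa\in(0,1)$ with $C\kappa\le\varepsilon^3$. Make the following choices in order. None depends on $N$, on the degree sequence or on the graph.

- A polynomial $\pi_0$ within $\kappa$ of $x_+$ on $[-B,B]$, and $L\ge1$, depending only on $\pi_0$ and $B$, with $\|\pi_0(M)\|_{\infty\to\infty}\le L$.
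- A number $\theta>0$ with $6t\Delta^{5/2}L^2\sqrt{2\theta}\le\kappa$.
- A number $p\in(0,1/3)$ such that every law on three points with an atom of mass at least $1-3p$ has entropy at most $\theta$.
- A polynomial $\pi_1$, of degree $R$ say, within $\kappa p$ of $x_+$ on $[-B,B]$.
- A bound $K$ on the number of colours of $c_R$ when $c_0$ has at most $3\Delta$ colours.

Whp, the conclusion of Lemma 7 holds for $(K,\theta)$, and $\|M_+\|_F^2\le\kappa^2pn/3$. Fix a graph with these two properties. Fix any $f\in[-1,1]^V$ and put $z=M_+f$.

*Step 3: a sparse labelling.* We use Maurey's sampling argument. Independently for each $v$, let $\zeta_v=\operatorname{sign}(f_v)/p$ with probability $p|f_v|$, and let $\zeta_v=0$ otherwise. Then $\zeta_v$ has mean $f_v$ and variance at most $1/p$.

The mean of $\|M_+\zeta-z\|^2$ is thus at most $\|M_+\|_F^2/p\le\kappa^2n/3$. The mean size of the support of $\zeta$ is at most $pn$. By Markov's inequality, some outcome satisfies
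$$\|M_+\zeta-z\|\le\kappa\sqrt n,\qquad|\operatorname{supp}\zeta|\le3pn .$$

Fix this outcome and let $c_0(v)=(d_v,\zeta_v)$. With $v$ uniform in $V$, we have $s(c_0)=(n/N)\operatorname{Ent}(\zeta_v\mid d_v)\le\theta$. Lemma 7 covers all colourings, including those that depend on the graph. Hence
$$s(c_0)-\Phi(c_R)\le2\theta.\tag{8}$$

*Step 4: local approximation.* The matrix $M$ maps functions of $c_k$ to functions of $c_{k+1}$. This is clear for $A$ and $\Lambda_t$. The rank-one term produces a multiple of $\mathbf d$, which is a function of $c_0$.

So $y=\pi_1(M)\zeta$ is a function of $c_R$. Since $\|\zeta\|\le\sqrt n/p$, we have $\|y-M_+\zeta\|\le\kappa\sqrt n$, and hence $\|y-z\|\le2\kappa\sqrt n$.

Let $y'$ be the coordinatewise truncation of $y$ to $[-L,L]$. It is again a function of $c_R$. The vector $z_0=\pi_0(M)f$ lies in $[-L,L]^V$ and satisfies $\|z_0-z\|\le\kappa\sqrt n$. Therefore $\|y'-z_0\|\le\|y-z_0\|\le3\kappa\sqrt n$, and
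$$\|y'-z\|\le4\kappa\sqrt n .$$

Apply Proposition 9 to $y'/L$. By (8) and the choice of $\theta$, we get $\langle y',My'\rangle\le\kappa n$. As $\|z\|\le B\sqrt n$,
$$\langle f,M_+^3f\rangle=\langle z,Mz\rangle\le\kappa n+B\|z-y'\|\big(\|z\|+\|y'\|\big)\le C\kappa n .$$
Hölder's inequality in an eigenbasis of $M$ now gives
$$\langle f,M_+f\rangle\le\langle f,M_+^3f\rangle^{1/3}\|f\|^{4/3}\le\varepsilon n .\qquad\square$$

## 6. Proof of Theorem 3

We join the bounded and the localized estimates by separating small and large entries, in the spirit of [FKS].

**Lemma 11.** For all $B,\varepsilon,\gamma>0$ there is $\varepsilon'>0$ with the following property. Let $M$ be a symmetric $n\times n$ matrix with absolute row sums at most $B$. Suppose that

(i) $\langle f,Mf\rangle\le\varepsilon'n$ for all $f\in[-1,1]^n$;

(ii) $\langle f,Mf\rangle\le\varepsilon\|f\|^2$ for all $f$ with at most $\gamma n$ nonzero entries.

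Then $M\preceq3\varepsilon I$.

*Proof.* Choose an integer $m$ with $2B/\sqrt m\le\varepsilon$. Put $L_j=\gamma^{-1/2}(1+4B/\varepsilon)^j$ and $\varepsilon'=\varepsilon/(2L_m^2)$.

Let $\|f\|^2=n$. For some $0\le j<m$, the restriction $f_2$ of $f$ to $\{L_j<|f|\le L_{j+1}\}$ has $\|f_2\|^2\le n/m$. Let $f_1$ and $f_3$ be the restrictions to $\{|f|\le L_j\}$ and $\{|f|>L_{j+1}\}$.

- Removing $f_2$ changes $\langle f,Mf\rangle$ by at most $2B\|f_2\|\|f\|\le\varepsilon n$.
- By (i), $\langle f_1,Mf_1\rangle\le L_j^2\varepsilon'n\le\varepsilon n/2$.
- The support of $f_3$ has size at most $n/L_0^2=\gamma n$. By (ii), $\langle f_3,Mf_3\rangle\le\varepsilon n$.
- Since $\|f_3\|_1\le n/L_{j+1}$, we have $2|\langle f_3,Mf_1\rangle|\le2BL_jn/L_{j+1}\le\varepsilon n/2$.

The total is at most $3\varepsilon n$. $\square$

*Bounded degrees, fixed $t$.* Apply Lemma 11 to $M=\pm A_0-\Lambda_t$. Lemma 6 supplies $\gamma$ and (ii). Proposition 10, with $\varepsilon'$ in place of $\varepsilon$, supplies (i). So for every $\varepsilon>0$, whp,
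$$\pm A_0\preceq\Lambda_t+\varepsilon I.\tag{9}$$

*Arbitrary degrees, fixed $t$.* Choose an integer $k\ge2t/\varepsilon$. Split each vertex of degree at least $2k$ into vertices with degrees in $[k,2k)$, by a partition of its half-edges fixed in advance. The same matching defines a configuration model $G'$ with the same $N$ and with degrees below $2k$. Denote its matrices by $A_0'$ and $D'$.

Given $f\in\mathbb R^V$, let $f'$ take the value $f_v$ on every piece of $v$. Then
$$\langle f',A_0'f'\rangle=\langle f,A_0f\rangle,\qquad\langle f',D'f'\rangle=\langle f,Df\rangle,\qquad\|f'\|^2\le\|f\|^2+\frac{\langle f,Df\rangle}k .$$
Apply (9) to $G'$ with $\varepsilon/2$, and use $I\preceq D'$. This gives, whp,
$$\pm A_0\preceq\Lambda_t+(t/k+\varepsilon/2)D\preceq\Lambda_t+\varepsilon D .$$

*All $t$ at once.* Take an integer $m\ge2/\varepsilon$. Apply the last bound, with $\varepsilon/2$, at the finitely many points $t_j=m/j$, $1\le j\le m$. Given $t\ge1$, let $j=\lceil m/t\rceil$. Then $t_j\le t$ and $1/t_j\le1/t+1/m$. Hence $\Lambda_{t_j}\preceq\Lambda_t+(\varepsilon/2)D$, which proves the inequality in Theorem 3.

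The eigenvalue count follows because $A-A_0$ is positive semidefinite of rank one. $\square$

## 7. Proofs of Theorem 1 and Corollary 4

For a finite set $\mathcal S$ of degrees, an *$\mathcal S$-tree* is a finite tree $T$ with labels $\ell(x)\in\mathcal S$ such that $\deg_T(x)\le\ell(x)$ for every vertex $x$.

**Lemma 12.** Fix an $\mathcal S$-tree $T$ and $\sigma>0$. Suppose $m_d\ge\sigma N$ for all $d\in\mathcal S$. Then whp $G$ contains the disjoint union of two copies of $T$ as an induced subgraph, with each vertex having degree in $G$ equal to its label.

*Proof.* Root $T$ and make $k$ attempts to find a copy. In each attempt, start at an untouched vertex whose degree is the label of the root, and reveal one partner for each edge of $T$ in breadth-first order. Abandon the attempt as soon as a partner does not lie at an untouched vertex of the required degree.

At most $k|T|$ vertices are ever touched. So for large $N$, each attempt succeeds with conditional probability at least $(\sigma/2)^{|T|}$. The probability of any further edge among the vertices of successful attempts is $O_k(1/N)$. Let $N\to\infty$ and then $k\to\infty$. $\square$

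**Proof of Theorem 1.** (a) Take $t=\sqrt{\delta-1}$. The ratio $\varphi_t(d)/d=t^{-1}+(t-t^{-1})/d$ is nonincreasing in $d$, and equals $\rho_\delta$ at $d=\delta$. So $\Lambda_t\preceq\rho_\delta D$, and Theorem 3 gives the claim.

(b) Apply Lemma 12 to the ball of radius $r$ in the $\delta$-regular tree, with all labels equal to $\delta$. Its extreme adjacency eigenvalues tend to $\pm2\sqrt{\delta-1}$ as $r\to\infty$. Cauchy interlacing for $D^{-1/2}AD^{-1/2}$ then gives $\omega_2\ge\rho_\delta-\varepsilon$ and $\omega_n\le-\rho_\delta+\varepsilon$ whp. Combine this with (a). $\square$

**Proof of Corollary 4.** Conditionally on its degrees, $G(n,c/n)$ is a uniform simple graph. Whp $N=(c+o(1))n$ and $\sum_vd_v^2=O(N)$. So Theorem 3 applies after removing the isolated vertices. Its inequality extends to them because $\varphi_t(0)\ge0$.

(a) For $t=\sqrt{1+\tau}$ we have $\Lambda_t=(D+\tau I)/t$. Theorem 3 and interlacing give the upper bound. For each fixed $k$, whp at least two components are stars with $k$ leaves. Each contributes the eigenvalue $\sqrt{k/((k+\tau)(1+\tau))}$. Letting $k\to\infty$ gives the lower bound.

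(b) We have $-A\preceq-A_0\preceq\Lambda_t+\varepsilon D$. Hence $-\operatorname{tr}(AX)\le n\varphi_t(N/n)+\varepsilon N$ for every feasible $X$. Take $t=\sqrt{c-1}$. $\square$

## 8. Proof of Theorem 2

For an $\mathcal S$-tree $T$, put $\rho_w(T)=\|W_T^{-1/2}A_TW_T^{-1/2}\|$, where $W_T=\operatorname{diag}(w(\ell(x)))$. Part (b) of the next lemma explains why the one-parameter Bethe–Hessian family gives sharp bounds for every choice of weights.

**Lemma 13.**

(a) If $r>\rho_w(G)$, then $rW$ is admissible for $G$.

(b) The supremum of $\rho_w(T)$ over all $\mathcal S$-trees is at least $\rho_w(\mathcal S)$.

*Proof.* Let $T$ be a finite tree with root $o$, and let $\Lambda$ be diagonal with $\Lambda-A_T$ positive definite. Put $g(T)=((\Lambda-A_T)^{-1})_{oo}>0$. Schur complements give two facts. First,
$$\frac1{g(T)}=\Lambda_{oo}-\sum_{T'}g(T'),\tag{10}$$
where $T'$ ranges over the subtrees rooted at the children of $o$. Second, if joining the roots of $T_1$ and $T_2$ by an edge preserves positive definiteness, then $g(T_1)g(T_2)<1$.

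(a) Take $\Lambda=rW$, lifted to the universal cover. On every finite subtree $T$ of the cover,
$$\Lambda-A_T\succeq(r-\rho_w(G))(\min w)\,I .$$
For $h\in\Omega_v$, take a lift of $v$ and delete the edge at it corresponding to $h$. Let $T_h^k$ be the ball of radius $k$ around this lift in what remains.

The numbers $g(T_h^k)$ are bounded, by the last display. They are nondecreasing in $k$, by (10) and induction. By the two facts above, their limits $g_h$ satisfy (1).

(b) Let $r$ exceed the supremum, and take $\Lambda=rW_T$ on each $\mathcal S$-tree $T$. Consider the rooted $\mathcal S$-trees whose root $o$ has at most $\ell(o)-1$ children. Let $g_*>0$ be the supremum of $g(T)$ over this class.

Joining two copies of such a tree at their roots gives an $\mathcal S$-tree. So $g_*\le1$.

For $d\in\mathcal S$, attaching $d-1$ copies of such a tree $T$ to a new root labelled $d$ gives another tree in the class. By (10), $1/g_*\le rw(d)-(d-1)g(T)$. Take the supremum over $T$ and put $t=1/g_*\ge1$. We get $\varphi_t(d)\le rw(d)$ for every $d\in\mathcal S$. Hence $r\ge\rho_w(\mathcal S)$. $\square$

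To prove Theorem 2, it suffices to treat sequences of degree sequences along which every frequency $m_d/n$ converges, since every sequence has such a subsequence. Let $\mathcal S$ be the set of degrees with positive limiting frequency. Fix $\varepsilon\in(0,1)$.

A subtree of $G$ lifts to the universal cover. So Lemmas 12 and 13(b) give, whp,
$$\rho_w(G)\ge\rho_w(\mathcal S)-\varepsilon.\tag{11}$$

*Upper bound.* Put $\Lambda=(\rho_w(G)+\varepsilon)W$ and $M=\pm A_0-\Lambda$. The entries of $\Lambda$ are bounded by a constant, since $\rho_w(G)\le\Delta/\min w$. By Lemma 13(a), $\Lambda$ is admissible. So Lemma 6 gives hypothesis (ii) of Lemma 11.

Let $t$ attain the minimum in the definition of $\rho_w(\mathcal S)$. By (11), $\Lambda_{vv}\ge\varphi_t(d_v)$ whenever $d_v\in\mathcal S$, and thus for all but $o(n)$ vertices. Hence $\langle f,\Lambda_tf\rangle\le\langle f,\Lambda f\rangle+o(n)$, uniformly over $f\in[-1,1]^V$. Proposition 10 then gives hypothesis (i).

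By Lemma 11, whp $\pm A_0\preceq\Lambda+3\varepsilon I$. Therefore
$$\|W^{-1/2}A_0W^{-1/2}\|\le\rho_w(G)+\varepsilon+3\varepsilon/\min w .$$

*Lower bound.* This part is deterministic. Let $Z=W^{-1/2}AW^{-1/2}$, and let $\tilde Z$ be its lift. Choose a finitely supported unit vector $u\ge0$ on the cover with $\langle u,\tilde Zu\rangle\ge\rho_w(G)-\varepsilon$.

Root each tree of the cover and sort its edges by depth modulo $k$. Delete the class that contributes least to $\langle u,\tilde Zu\rangle$. The remaining components have at most $(\Delta+1)^k$ vertices each. One of them therefore supports a unit vector $u'\ge0$ with
$$\langle u',\tilde Zu'\rangle\ge(1-1/k)(\rho_w(G)-\varepsilon).$$

Define $f_v=(\sum_xu'(x)^2)^{1/2}$, where $x$ ranges over the lifts of $v$. This is a unit vector. The lifts of a directed edge of $G$ form a bijection between the fibres over its two ends. So Cauchy–Schwarz gives $\langle f,Zf\rangle\ge\langle u',\tilde Zu'\rangle$.

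The support of $f$ has at most $(\Delta+1)^k$ vertices, so replacing $A$ by $A_0$ changes this quadratic form by $O_k(1/N)$. Since $k$ and $\varepsilon$ are arbitrary,
$$\|W^{-1/2}A_0W^{-1/2}\|\ge\rho_w(G)-o(1).$$
This proves the first assertion of Theorem 2.

Finally, suppose all degrees lie in $\mathcal S$. Then $\Lambda_t\preceq\rho_w(\mathcal S)W$ for the minimizing $t$. So (9) bounds the norm by $\rho_w(\mathcal S)+o(1)$ whp. Together with (11) and the first assertion, this proves the second. $\square$

## References

[BS] Á. Backhausz, B. Szegedy. On large-girth regular graphs and random processes on trees. *Random Structures Algorithms* 53 (2018).

[Bo] C. Bordenave. A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. *Ann. Sci. Éc. Norm. Supér.* 53 (2020).

[BCa] C. Bordenave, P. Caputo. Large deviations of empirical neighborhood distribution in sparse random graphs. *Probab. Theory Related Fields* 163 (2015).

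[BCo] C. Bordenave, B. Collins. Eigenvalues of random lifts and polynomials of random permutation matrices. *Ann. of Math.* 190 (2019).

[BLM] C. Bordenave, M. Lelarge, L. Massoulié. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. *Ann. Probab.* 46 (2018).

[Bw1] L. Bowen. A measure-conjugacy invariant for free group actions. *Ann. of Math.* 171 (2010).

[Bw2] L. Bowen. Strong convergence of the degree regular block model by the polynomial method. arXiv:2612.17118.

[BDH] G. Brito, I. Dumitriu, K. D. Harris. Spectral gap in random bipartite biregular graphs and applications. *Combin. Probab. Comput.* 31 (2022).

[BFSU] A. Broder, A. Frieze, S. Suen, E. Upfal. Optimal construction of edge-disjoint paths in random graphs. *SIAM J. Comput.* 28 (1998).

[CGTV] C.-F. Chen, J. Garza-Vargas, J. Tropp, R. van Handel. A new approach to strong convergence. *Ann. of Math.* (2026).

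[DCT] L. Dall'Amico, R. Couillet, N. Tremblay. Optimal Laplacian regularization for sparse spectral community detection. arXiv:1912.01419.

[DM] A. Dogon, G. Maor. Strong convergence for zig-zag products and typical spectra of irregular graphs. arXiv:2611.09732.

[DMc] D. Dong, T. McKenzie. The Bethe–Hessian down to the percolation threshold. arXiv:2608.16672.

[FM] Z. Fan, A. Montanari. How well do local algorithms solve semidefinite programs? *STOC* 2017.

[F] J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. *Mem. Amer. Math. Soc.* 195 (2008).

[FKS] J. Friedman, J. Kahn, E. Szemerédi. On the second eigenvalue in random regular graphs. *STOC* 1989.

[GMS] C. Gkantsidis, M. Mihail, A. Saberi. Conductance and congestion in power law graphs. *SIGMETRICS* 2003.

[Gr] Y. Greenberg. *On the spectrum of graphs and their universal covering.* PhD thesis, Hebrew University of Jerusalem, 1995.

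[Ha] T. Hayes. A simple condition implying rapid mixing of single-site dynamics on spin systems. *FOCS* 2006.

[HMY] J. Huang, T. McKenzie, H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.

[J] S. Janson. The probability that a random multigraph is simple. *Combin. Probab. Comput.* 18 (2009).

[SKZ] A. Saade, F. Krzakala, L. Zdeborová. Spectral clustering of graphs with the Bethe Hessian. *NeurIPS* 2014.

[SZ] L. Stephan, Y. Zhu. Community detection with the Bethe-Hessian. *COLT* 2025; arXiv:2411.02835.
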